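# The G-closure of strongly anisotropic nematic dielectrics in three dimensions: optimal bounds and textures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the G-closure of the three-dimensional operators $-\operatorname{div}(\mathsf D(Q_k)\nabla\,\cdot\,)$, where $\mathsf D$ is the dielectric tensor of a nematic and the order tensors $Q_k$ converge weakly. We assume $\epsilon_\parallel\ge 64\,\epsilon_\perp$. Equivalently, we determine all effective conductivity tensors of polycrystals made of one strongly anisotropic uniaxial crystal. The lower boundary of the G-closure is an explicit surface, attained by nested assemblages of spheres, cylinders and layers. It is not semialgebraic when $\sqrt{\epsilon_\parallel/\epsilon_\perp}$ is irrational. The matching bound is a new quasiconvexity inequality for $3\times3$ gradients.

## 1 Introduction

Nematic liquid crystals and nematic elastomers are uniaxial dielectrics whose axis, the director, can vary from point to point. In large samples the director forms fine textures. The electric field then responds to an effective dielectric tensor, which the average order tensor does not determine.

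In their study of nematic bilayers, Cesana and León Baldelli [6] pass to the limit in Gauss law along strongly convergent order tensors. They leave open the characterisation of the G-closure under weak convergence. This is the uniaxial case of a classical question: which effective tensors can be produced by mixing a crystal with its own rotations?

In the plane the answer follows from duality, see [8]. In three dimensions, Avellaneda, Cherkaev, Lurie and Milton [5] proved a lower bound by means of a quadratic null Lagrangian. For uniaxial crystals they showed that it is attained by the sphere assemblage of Schulgasser [13], and along a curve of laminates of that assemblage with the crystal. Nesi and Milton [11] and Albin, Nesi and Palombaro [2, 3] found further attainable points for biaxial crystals. To our knowledge, the full G-closure has not been determined for any anisotropic crystal in three dimensions.

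The main contribution of this paper, Theorem 1, is its determination for uniaxial crystals with $\epsilon_\parallel\ge64\,\epsilon_\perp$. This answers the question of [6] in that range. The boundary involves a power law of the kind found by Nesi [10], Astala and Miettinen [4], and Milton and Nesi [9] for planar two-phase mixtures, where radially coated discs are optimal. Their bounds rest on planar quasiconformal maps.

From the mathematical standpoint, we start from the recent proof by Agazzi et al. [1] that the Burkholder–Šverák function on $2\times2$ matrices is quasiconvex. We use their theorem, and we also use the device on which their proof rests: the $L^2$-projection onto a convex gradient constraint. Two further steps are needed in three dimensions. First, we apply the planar inequality on the level surfaces of a potential, which gives inequalities for bounded $3\times3$ gradients. Second, we remove the bound by a vectorial projection onto a convex set with cubic boundary. A weighted sum of the resulting inequalities is sharp.

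The outline is as follows. Section 2 sets up the problem. Section 3 states the results and constructs the optimal textures. Section 4 proves the lower bound, and Section 5 draws consequences. Two auxiliary lemmas are proved in the Appendix.

### 1.1 Notation

We write $F:G$ for the inner product of matrices, $|F|$ for the associated norm, $\|F\|$ for the operator norm, and $x_+=\max(x,0)$. A prime on a vector or matrix selects the components with indices $2,3$.

Every $F\in\mathbb R^{3\times3}$ equals $R_1\operatorname{diag}(f)R_2$ with $R_i\in SO(3)$ and $f_1\ge f_2\ge|f_3|$. We call $f$ the *signed singular values* of $F$, and regard functions of $f$ as functions of $F$. The elementary symmetric polynomials of $f$ are $\sigma_1,\sigma_2$ and $\sigma_3=\det F$.

Brackets $\langle\cdot\rangle$ denote the average over the unit cube. The space $\mathcal V(\overline F)$ consists of the Lipschitz maps $u:\mathbb R^3\to\mathbb R^3$ such that $u(x)-\overline Fx$ is $\mathbb Z^3$-periodic.

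## 2 Setting of the problem

**Order tensors.** As in [6], $\mathcal Q_B$ is the set of symmetric traceless matrices with eigenvalues in $[-\frac13,\frac23]$, and $\mathcal Q_U$ is its subset of uniaxial tensors. The Frank tensors are $\mathcal Q_{Fr}=\{n\otimes n-\frac13I:|n|=1\}$. The letter $X$ stands for $Fr$, $U$ or $B$.

**Dielectric tensor.** We normalise $\epsilon_\perp=1$ and set $\beta=\epsilon_\parallel/\epsilon_\perp>1$ and $K=\sqrt\beta$. Then
$$\mathsf D(Q)=I+(\beta-1)\big(Q+\tfrac13I\big),\qquad \mathsf D(\mathcal Q_B)=\{D=D^T:\ D\ge I,\ \operatorname{tr}D=\beta+2\}.$$

**G-closure.** A periodic measurable field $Q$ with values in $\mathcal Q_X$ has a homogenised tensor $D$, given by
$$\operatorname{tr}(\overline FD\overline F^T)=\inf_{u\in\mathcal V(\overline F)}\big\langle\operatorname{tr}(\nabla u\,\mathsf D(Q)\nabla u^T)\big\rangle. \tag{1}$$
Let $\mathcal G_X$ be the closure of the set of these tensors. We use the following standard facts [8, 12].

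- A measurable field $D(x)$ on a bounded domain is the G-limit of a sequence $\mathsf D(Q_k)$, with $Q_k\in\mathcal Q_X$ a.e., if and only if $D(x)\in\mathcal G_X$ a.e. After passing to a subsequence, $Q_k$ converges weakly.
- The set $\mathcal G_X$ is invariant under rotations and closed under further homogenisation.
- Layering diagonal tensors with normal $e_i$ gives the harmonic mean of the $i$-th entries and the arithmetic mean of the others.

**The extremal surface.** Define $\gamma\in(0,1)$ and $s\in(1,K)$ by
$$\beta\gamma(1+\gamma)=2,\qquad s=\beta\gamma=\frac2{1+\gamma},\qquad\text{so that}\quad s^2=\beta(2-s).$$
For $\tau\in[s,K]$ and $\theta\in[0,1]$ set
$$\chi(\tau)=\left(\frac{(K-\tau)(K+s)}{(K+\tau)(K-s)}\right)^{K}$$
and
$$d_1=1+\theta(s-1)\chi(\tau),\qquad d_2=1+\theta(\tau-1),\qquad \frac1{d_3}=\frac{1-\theta}\beta+\frac\theta\tau. \tag{2}$$

**Energy density.** Define $z>0$ by
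$$z^2(\beta-\tau^2)=(\beta-s^2)\chi(\tau). \tag{3}$$
Since $\chi'/\chi=-2\beta/(\beta-\tau^2)$, the variable $z$ decreases from $1$ to $0$ as $\tau$ runs from $s$ to $K$. The inverse function $\tau(z)$ is continuous on $[0,1]$ and solves
$$z\,\tau'(z)=-\frac{\beta-\tau^2}{\beta-\tau},\qquad\tau(1)=s. \tag{4}$$
For $f_1\ge f_2\ge f_3\ge0$ we put
$$\Psi(f)=f_1^2+f_2^2+\beta f_3^2-\frac1\beta\big(\beta f_3-\tau(f_2/f_1)\,f_2\big)^2,\qquad\Psi(0)=0.$$

## 3 The G-closure

### 3.1 Main results

**Theorem 1 (G-closure).** *Let $\beta\ge64$, and let $X$ be any of $Fr,U,B$. A symmetric matrix with eigenvalues $\lambda_1\le\lambda_2\le\lambda_3$ belongs to $\mathcal G_X$ if and only if*
$$\lambda_1+\lambda_2+\lambda_3\le\beta+2\quad\text{and}\quad\lambda_i\ge d_i(\theta,\tau),\ \ i=1,2,3, \tag{5}$$
*for some $(\theta,\tau)\in[0,1]\times[s,K]$.*

*Proof.* We have $\mathcal G_{Fr}\subset\mathcal G_U\subset\mathcal G_B$. The claim follows from the inner bound of Proposition 1 and the outer bound of Proposition 2. ∎

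The outer bound rests on the following inequality, whose proof is postponed to Section 4.

**Theorem 2 (Lower bound inequality).** *Let $\beta\ge64$ and $\overline F=\operatorname{diag}(\bar f)$ with $\bar f_1\ge\bar f_2\ge\bar f_3\ge0$. Set $W(f)=f_1^2+f_2^2+\beta f_3^2$. Then*
$$\langle W(\nabla u)\rangle\ge\Psi(\bar f)\qquad\text{for all }u\in\mathcal V(\overline F).$$

### 3.2 Inner and outer bounds

**Proposition 1 (Inner bound).** *For every $\beta>1$, every matrix satisfying (5) belongs to $\mathcal G_{Fr}$.*

*Proof.* We use assemblages of neutral inclusions, see [8, Chapter 7].

**Spheres** [13]. Take $n=x/|x|$ in the unit ball. For each $\xi\in\mathbb R^3$, the potential $|x|^{\gamma-1}\xi\cdot x$ solves Gauss law. It has boundary values $\xi\cdot x$ and normal flux $s\,\xi\cdot x$. Hence $sI\in\mathcal G_{Fr}$.

**Cylinders.** Let $r=|x'|$ and $\tau<K$. In the cylinder $r<1$, fill the core $r^2<\chi(\tau)$ with the medium $sI$, and take $n=x'/r$ outside the core. Transverse potentials have the form $\varrho(r)\,\xi'\cdot x'/r$. Here $\varrho$ is linear in the core and $\beta r(r\varrho')'=\varrho$ in the coating.

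The ratio $y=\beta r\varrho'/\varrho$ equals $s$ at the interface and solves $ry'=1-y^2/\beta$. Therefore $r^2\chi(y)$ is constant and $y(1)=\tau$. The axial potential is $x_1$. The assemblage thus has effective tensor
$$\operatorname{diag}\big(1+(s-1)\chi(\tau),\ \tau,\ \tau\big).$$
The case $\tau=K$ follows by closure.

**Layers.** Laminate this medium, in proportion $\theta$, with $\operatorname{diag}(1,1,\beta)$, using the normal $e_3$. The result is $\operatorname{diag}(d_1,d_2,d_3)$.

**Filling.** If two diagonal elements of $\mathcal G_{Fr}$ have the same $i$-th entry, lamination with normal $e_i$ gives the segment joining them. Applying this twice, starting from the directors $e_1,e_2,e_3$, shows that $\mathsf D(\mathcal Q_B)\subset\mathcal G_{Fr}$.

By (1), every $D\in\mathcal G_B$ satisfies $D\ge I$ and $\operatorname{tr}D\le\beta+2$. A diagonal $D\in\mathcal G_{Fr}$ can therefore be joined, within $\mathcal G_{Fr}$, to
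$$D+(\beta+2-\operatorname{tr}D)\,e_i\otimes e_i\in\mathsf D(\mathcal Q_B).$$
So the entries of $\operatorname{diag}(d)$ may be raised one at a time, as long as the trace stays at most $\beta+2$. ∎

**Proposition 2 (Outer bound).** *If $\beta\ge64$, every element of $\mathcal G_B$ satisfies (5).*

*Proof.* Let $\operatorname{diag}(\lambda)\in\mathcal G_B$. We already know that $\lambda_1\ge1$ and that the trace bound holds.

For $\tau<K$, take $\bar f=(1,z,\tau z/d_3)$ with $z$ as in (3). Its entries are positive and ordered. By (2), (3) and $\beta-s^2=\beta(s-1)$,
$$\sum_id_i\bar f_i^2-\Psi(\bar f)=\theta\big[(s-1)\chi(\tau)-z^2(1-\tau^2/\beta)\big]=0. \tag{6}$$
Since $\operatorname{tr}(F\mathsf D(Q)F^T)\ge W(F)$ for $Q\in\mathcal Q_B$, formula (1) and Theorem 2 give
$$\sum_i(\lambda_i-d_i)\bar f_i^2\ge0. \tag{7}$$

If $\lambda_2\ge K$, then (5) holds with $(\theta,\tau)=(1,K)$. Otherwise let $\tau$ range over $[\tau_0,K]$, where $\tau_0=\max(s,\lambda_2)$. Choose $\theta=(\lambda_2-1)/(\tau-1)$, so that $d_2=\lambda_2$.

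At $\tau=\tau_0$ we have $d_3\le\lambda_3$. Indeed, if $\tau_0=\lambda_2$ then $d_3=\lambda_2$. If $\tau_0=s$ then $d_1=\lambda_2\ge\lambda_1$, and (7) applies.

If also $d_3\le\lambda_3$ at $\tau=K$, where $d_1=1$, we are done. If not, then $d_3=\lambda_3$ for some $\tau<K$, and (7) yields $\lambda_1\ge d_1$. ∎

## 4 The lower bound

Throughout this section $\beta\ge64$. By homogeneity we assume $\bar f_1=1$.

### 4.1 Estimates on the energy density

Set $j(z)=z\tau(z)$ and $c(z)=-2zj''(z)$. From (4),
$$j'=\frac{\beta(\tau-1)}{\beta-\tau},\qquad c=\frac{2\beta(\beta-1)(\beta-\tau^2)}{(\beta-\tau)^3},\qquad\frac{zc'}c=\frac{\tau^2+2\beta\tau-3\beta}{(\beta-\tau)^2}. \tag{8}$$
In particular $j'(1)=s/2$ and $c(0)=0$. The function $c(z)/z$ is integrable because $j'$ is bounded and monotone. We write
$$c_1=c(1)=\frac{2+\gamma}{1-\gamma^2},\qquad\kappa=c_1-s=\frac{3\gamma}{1-\gamma^2}.$$

**Lemma 1.**

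*a) $\displaystyle\Psi(f)=s\sigma_2+\int_0^1(rf_1-f_2)_+(rf_1-f_3)\,c(r)\,\frac{dr}r$.*

*b) $\int_0^1c=s$, $\ \int_0^1rc'=\kappa$, $\ \int_0^1r^2c'=c_1-2$.*

*c) $0\le2rc'\le c$, $\ 2r^2c'\le3(2-s)$, and $20\kappa\le s$.*

*d) With $a=f_2/f_1$ and $b=f_3/f_1$,*
$$\partial_1^2\Psi\ge\max\big\{2(1-ab),\ c_1(1-ab)-3(2-s)(1-a)(1-b)\big\}.$$

*Proof.* We have $\Psi(1,a,b)=1+a^2-j(a)^2/\beta+2bj(a)$. By homogeneity, *a)* amounts to the two identities
$$2j(a)=s(1+a)-\int_a^1(r-a)\frac cr\,dr,\qquad1+a^2-\frac{j(a)^2}\beta=sa+\int_a^1(r-a)c\,dr.$$
The first is Taylor's formula for $j$ at $1$. The second holds at $a=1$. By (8), both of its sides have derivative $2(j-aj')=s-\int_a^1c$. Letting $a\to0$ gives $\int_0^1c=s$ and $\int_0^1rc=1$. Integration by parts then gives *b)*.

For *c)*, the numerator in the last formula of (8) increases with $\tau$ and equals $\beta(s-1)>0$ at $\tau=s$. Since $\tau\le K$,
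$$0<\frac{rc'}c\le\frac{2(\tau-1)}{(K-1)^2}\le\frac2{K-1}<\frac12.$$
By (4), $|r\tau'|\le1$, so $\tau-1\le1+\log(1/r)\le1/r$. Moreover $\gamma<1/32$, whence $c_1<2.04$ and $s>1.93$. Therefore
$$2r^2c'\le\frac{4c_1}{(K-1)^2}\le\frac{256\,c_1}{49\,\beta}<\frac{11}\beta<\frac{3s^2}\beta=3(2-s),\qquad\frac\kappa s=\frac{3\gamma}{2(1-\gamma)}<\frac1{20}.$$

For *d)*, differentiate *a)* twice and integrate by parts:
$$\partial_1^2\Psi=2\int_a^1rc\,dr+a(a-b)c(a)=c_1(1-ab)-\int_a^1(r^2-ab)c'\,dr.$$
This is at least $(1-ab)\big(c_1-\int_a^1r^2c'\big)$. The first bound now follows from *b)*. The second follows from *c)* and $1-ab\le2(1-b)$. ∎

### 4.2 An inequality on level surfaces

For $A\in\mathbb R^{2\times2}$ with signed singular values $a_1\ge|a_2|$, and $r\ge0$, set
$$\ell_r(A)=\begin{cases}r^2+\det A,&a_1\le r,\\ r(a_1+a_2)=r\max_{R\in SO(2)}R:A,&a_1\ge r.\end{cases}$$
Theorem 1 of [1] states that $\ell_1-1$ is quasiconvex. By scaling and approximation, the mean of $\ell_r(A+\nabla\varphi)$ is at least $\ell_r(A)$ for every periodic Lipschitz $\varphi:\mathbb R^2\to\mathbb R^2$.

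On signed singular values of $3\times3$ matrices, define
$$Y_r=(r-f_2)_+(r-f_3),\qquad H_{r,\delta}=r(\delta\sigma_1-\sigma_2)+(\delta-f_1)Y_r.$$

**Lemma 2.** *Let $0\le r\le\delta$, and let $v\in\mathcal V(\overline F)$ satisfy $\operatorname{ess\,sup}\|\nabla v\|<\delta$. Then*
$$\langle H_{r,\delta}(\nabla v)\rangle\ge H_{r,\delta}(\overline F).$$

*Proof.* For $\|F\|<\delta$, put
$$A_{ik}=F_{ik}+\frac{F_{i1}F_{1k}}{\delta-F_{11}}\quad(i,k=2,3),\qquad\widetilde H(F)=(\delta-F_{11})\ell_r(A)+r\delta F_{11}-r\det F'.$$

**Integral inequality.** The map $x\mapsto y=(\delta x_1-v_1(x),x')$ is a bi-Lipschitz homeomorphism of $\mathbb R^3$ with Jacobian $\delta-\partial_1v_1$. In the variables $y$, the map $v'-\overline F'y'$ is periodic with periods $(\delta-1,1,1)$. By the chain rule, $\nabla_{y'}v'=A$.

We apply the planar inequality on each plane $y_1=\text{const}$ and change variables back:
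$$\langle(\delta-\partial_1v_1)\ell_r(A)\rangle\ge(\delta-1)\ell_r(\overline F').$$
The other terms of $\widetilde H$ are null Lagrangians. Hence $\langle\widetilde H(\nabla v)\rangle\ge\widetilde H(\overline F)=H_{r,\delta}(\overline F)$.

**Pointwise inequality.** It remains to show that $\widetilde H\le H_{r,\delta}$. There are three cases.

Suppose $r\le a_1$. Then $\widetilde H=r\,R:(\delta F-\operatorname{cof}F)$ for some rotation $R$ about $e_1$. The numbers $n_i=\delta f_i-f_jf_k$, where $\{i,j,k\}=\{1,2,3\}$, satisfy
$$n_i+n_j=(f_i+f_j)(\delta-f_k)\ge0.$$
For any rotation $R_0$, with angle $\alpha$ and unit axis $\nu$,
$$\sum_in_i-R_0:\operatorname{diag}(n)=(1-\cos\alpha)\sum_k\nu_k^2(n_i+n_j)\ge0.$$
Thus $\widetilde H\le r(\delta\sigma_1-\sigma_2)\le H_{r,\delta}$.

Suppose $r\ge\max(a_1,f_2)$. Using $(\delta-F_{11})\det A=\delta\det F'-\det F$, we find
$$H_{r,\delta}-\widetilde H=(\delta-r)\big[rf_1+f_2f_3-(rF+\operatorname{cof}F)_{11}\big].$$
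This is nonnegative because $\|rF+\operatorname{cof}F\|=rf_1+f_2f_3$. The latter identity follows from $(f_1\pm f_2)(r\pm f_3)\ge0$ and $(f_1\pm f_3)(r\pm f_2)\ge0$.

Finally, on the interval $a_1\le r\le f_2$ the difference $\widetilde H-H_{r,\delta}$ is convex in $r$. It is nonpositive at both endpoints by the previous cases. ∎

By Lemma 1*c)*, the weight $c/r-2c'$ is nonnegative. We set
$$Z=\int_0^1Y_r\,c'\,dr,\qquad\Lambda=\int_0^1(r\sigma_1+Y_r)\Big(\frac cr-2c'\Big)dr=(s-2\kappa)\sigma_1+\int_0^1Y_r\frac cr\,dr-2Z.$$
Dividing by $\delta$ in Lemma 2 and letting $\delta\to\infty$ gives
$$\langle\Lambda(\nabla u)\rangle\ge\Lambda(\overline F)\qquad\text{for all }u\in\mathcal V(\overline F). \tag{9}$$
Note that $\Lambda$ is nondecreasing in $f_3$. Also $Z\ge0$, with $Z=0$ when $f_2\ge1$.

### 4.3 Truncation of large fields

The optimal fields in the spheres of Proposition 1 are unbounded, so we must remove the gradient bound in Lemma 2 without loss. The next lemma is a vectorial counterpart of the scalar projection lemma in [1]. The scalar proof uses a comparison argument, which is unavailable for vector-valued maps.

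**Lemma 3 (Projection).** *Let $\mathcal K\subset\mathbb R^{3\times3}$ be compact and convex, with $\overline F$ in its interior, and let $u\in\mathcal V(\overline F)$. For every small $\varepsilon>0$ there is $v\in\mathcal V(\overline F)$ such that:*

*a) $\nabla v$ takes values in a compact subset of the interior of $\mathcal K$;*

*b) almost everywhere, $\nabla v=\nabla u$ or $\operatorname{dist}(\nabla v,\partial\mathcal K)\le2\varepsilon$;*

*c) $\langle(\nabla u-\nabla v):\nabla v\rangle\ge0$.*

We apply it to dilates of
$$\mathcal C=\{G\in\mathbb R^{3\times3}:\ |G|^2+(\det G)_+\le4\}.$$

**Lemma 4.** *The set $\mathcal C$ is convex. Let $G\in\partial\mathcal C$ have signed singular values $g$. Let $\mu_1\ge\mu_2\ge\mu_3\ge0$ be the singular values of $S=\frac12(G+\operatorname{cof}G)$, and set*
$$k=\tfrac12(|G|^2+\det G),\qquad\rho=2\sigma_1(g)-\sigma_2(g)-3+(2-g_1)(1-g_2)_+(1-g_3).$$
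*Then*
$$\mu_1\le1\le k,\qquad\rho\le2,\qquad k-\mu_1\ge\tfrac12,\qquad k-\mu_1-\mu_2\ge\tfrac18\rho_+.$$

Both lemmas are proved in the Appendix.

For $t\ge1$ we introduce the weights
$$p=3t^{-4},\qquad w=st^{-1}+\kappa t^{-4},\qquad\omega=-tw'=w+\kappa p,$$
and the functions
$$\begin{aligned}
U_t&=p\big[\kappa(2t\sigma_1-\sigma_2)+(2t-f_1)Z\big]+\frac\omega t\sigma_3=p\int_0^1H_{r,2t}\,c'\,dr+\frac\omega t\sigma_3,\\
V_t&=3\kappa pt^2+\omega(t\sigma_1-2t^2),\\
B_t&=w(2t-f_2-f_3)+w'(t-f_2)(t-f_3)+pZ.
\end{aligned}$$
Let $\Pi(t)=\prod_i(t-f_i)$. Since $\Pi'=3t^2-2t\sigma_1+\sigma_2$ and $\Pi'-\Pi/t=2t^2-t\sigma_1+\sigma_3/t$,
$$\begin{aligned}U_t-V_t&=(w\Pi)'+p(2t-f_1)Z\\&=w(t-f_2)(t-f_3)+ptZ+(t-f_1)B_t.\end{aligned} \tag{10}$$
For $f_3\ge0$ we define
$$\Phi_t=V_t+wY_t+ptZ+(t-f_1)_+B_t=\begin{cases}V_t,&t\le f_2,\\U_t+(f_1-t)_+B_t,&t\ge f_2.\end{cases} \tag{11}$$
We extend $\Phi_t$ as an even function of $f_3$.

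**Lemma 5.** *If $0\le f_3\le f_2\le t$ and $t\ge1$, then $0\le B_t\le\partial_1^2\Psi(t,f_2,f_3)$.*

*Proof.* Put $a=f_2/t$, $b=f_3/t$ and $P=t^{-3}$. Then
$$B_t=(s+\kappa P)(1-ab)-3\kappa P(1-a)(1-b)+pZ.$$
This is nonnegative because $3\kappa\le s$ and $(1-a)(1-b)\le1-ab$.

For $r\le1$ we have $Y_r\le r^2(1-a)(1-b)$. By Lemma 1*b)*, $pZ\le3P(c_1-2)(1-a)(1-b)$. As $s\le2$, it follows that
$$B_t\le(1-P)\,2(1-ab)+P\big[c_1(1-ab)-3(2-s)(1-a)(1-b)\big].$$
Lemma 1*d)* concludes the proof. ∎

**Proposition 3.** *For $t>1$ and $u\in\mathcal V(\overline F)$ we have $\langle\Phi_t(\nabla u)\rangle\ge U_t(\overline F)$.*

*Proof.* We prove two pointwise inequalities and then integrate.

**Inside the constraint.** We claim that
$$U_t(F)\le\Phi_t(F)\qquad\text{for }F\in t\,\mathcal C. \tag{12}$$
Here $f_1\le2t$. The function $U_t$ is affine in $f_3$, with slope
$$p\Big[(2t-f_1)\int_0^1\min(r,f_2)\,c'\,dr-\kappa f_2\Big]+\frac\omega tf_1f_2.$$
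This slope is nonnegative. If $f_1\ge t$, use $\omega\ge\kappa p$. If $f_1\le t$, use $t\min(r,f_2)\ge rf_2$ and $\int rc'=\kappa$. When $f_2\le t$, (12) now follows from (11) and $B_t\ge0$.

Suppose $f_2\ge t$. Since $U_t$ and $V_t$ are nondecreasing in $f_3$, it suffices to prove $U_t\le V_t$ at $(f_1,f_2,(f_3)_+)$, which still lies in $t\mathcal C$. So assume $f_3\ge0$. By convexity and symmetry, $\frac13\sigma_1I\in t\mathcal C$, hence $\sigma_1\le3t$. Thus
$$t-f_3\ge(f_1-t)+(f_2-t),$$
which gives $\Pi\ge0$ and $\Pi'\le0$. As $Z=0$ and $w'<0$, (10) yields $U_t\le V_t$.

**On the boundary.** We claim that for every $G\in\partial\mathcal C$ and every matrix $F$,
$$U_t(tG)+\omega t^2(F-G):S\le\Phi_t(tF). \tag{13}$$
We use the notation of Lemma 4. Let $f_i\ge0$ be the ordinary singular values of $F$, and put $x_i=(1-f_i)_+$. Set $\eta=\kappa p/\omega$. Then $\eta\le3\kappa/(s+4\kappa)\le\frac18$ by Lemma 1*c)*.

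For $r\le1$ we have $Y_r(tg)\le rt(1-g_2)_+(1-g_3)$, so $Z(tg)\le\kappa t(1-g_2)_+(1-g_3)$. Also $G:S-\det G=k$. By von Neumann's trace inequality, the left side of (13) is at most
$$3\kappa pt^2+\omega t^2\Big(\sum_i\mu_if_i-k+\eta\rho\Big).$$
Dropping the terms containing $Z\ge0$ in (11), the right side is at least
$$3\kappa pt^2+\omega t^2\big(\sigma_1(f)-2+(1-\eta)\sigma_2(x)-\sigma_3(x)\big).$$
It therefore suffices to show that, for all $f\in[0,\infty)^3$,
$$\sum_i\mu_if_i-k+\eta\rho\le\sigma_1(f)-2+(1-\eta)\sigma_2(x)-\sigma_3(x).$$
Since $\mu_i\le1$, we may restrict to $f\in[0,1]^3$. There both sides are affine in each variable, so we need only check the vertices. At a vertex with $0,1,2,3$ entries equal to $1$, the right side is $-3\eta,-\eta,0,1$ respectively. The required inequalities are
$$\eta(\rho+3)\le k,\qquad\eta(\rho+1)\le k-\mu_1,\qquad\eta\rho\le k-\mu_1-\mu_2,$$
together with $\mu_3\le1$. They follow from Lemma 4 and $\eta\le\frac18$.

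**Integration.** The matrix $\overline F$ lies in $\mathcal C$, hence in the interior of $t\mathcal C$. Let $v$ be given by Lemma 3 with $\mathcal K=t\mathcal C$. Then $\operatorname{ess\,sup}\|\nabla v\|<2t$. Lemma 2 and $\langle\det\nabla v\rangle=\det\overline F$ give $\langle U_t(\nabla v)\rangle\ge U_t(\overline F)$.

The field $\operatorname{cof}\nabla v$ is divergence free. With Lemma 3*c)*, this gives
$$U_t(\overline F)\le\Big\langle U_t(\nabla v)+\frac\omega2(\nabla u-\nabla v):\big(\nabla v+t^{-1}\operatorname{cof}\nabla v\big)\Big\rangle.$$
Where $\nabla v=\nabla u$, the integrand is at most $\Phi_t(\nabla u)$ by (12). Elsewhere it is at most $\Phi_t(\nabla u)+o(1)$, uniformly as $\varepsilon\to0$, by Lemma 3*b)*, (13) and uniform continuity. Let $\varepsilon\to0$. ∎

### 4.4 Proof of Theorem 2

For $f_3\ge0$ set
$$\Theta=\Lambda+\int_1^\infty\Phi_t\,dt-c_1,\qquad T=\Lambda+\int_1^\infty U_t\,dt-c_1.$$
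The integrals converge locally uniformly, because $\Phi_t=U_t=O(t^{-2})$ for large $t$. On $(1,\infty)$ we have $\int p=1$, $\int2tp=3$ and $\int\omega/t=c_1$. Hence
$$T=s\sigma_2-c_1\Pi(1)+\int_0^1Y_r\frac cr\,dr+(1-f_1)Z.$$

Fix $f_2,f_3$. Put $t_0=\max(1,f_2)$, and let $L(f_1)$ be the tangent line to $\Psi(\cdot,f_2,f_3)$ at $t_0$. We claim that
$$\Theta=L(f_1)+\int_{t_0}^\infty(f_1-t)_+B_t\,dt. \tag{14}$$

If $f_2\le1$, Lemma 1*a)* shows that $T=\Psi$ at $f_1=1$, and that
$$\partial_1\Psi(1,f_2,f_3)=s(f_2+f_3)+\int_0^1c\,\partial_rY_r\,dr=s(f_2+f_3)+c_1Y_1-Z.$$
This is the slope of $T$, which is affine in $f_1$. So $T=L$, and (14) follows from (11).

If $f_2>1$, then $T=s\sigma_2-c_1\Pi(1)$. By (10), $\int_1^{f_2}(V_t-U_t)\,dt=c_1\Pi(1)$. Lemma 1*a)* gives $L=s\sigma_2$, and (14) follows again.

We now compare (14) with $\Psi$. If $f_1\ge t_0$, Taylor's formula and Lemma 5 give $\Theta\le\Psi$. If $f_1\le t_0$, the same follows from $\partial_1^2\Psi\ge0$. Hence $\Theta\le\Psi\le W$ for $f_3\ge0$.

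Since $W$ and $\Phi_t$ are even in $f_3$ and $\Lambda$ is nondecreasing in $f_3$, the inequality
$$W\ge\Lambda+\int_1^\infty\Phi_t\,dt-c_1$$
holds on all matrices. By (9) and Proposition 3,
$$\langle W(\nabla u)\rangle\ge\Lambda(\overline F)+\int_1^\infty U_t(\overline F)\,dt-c_1=T(\bar f)=\Psi(\bar f).\qquad∎$$

## 5 Physical implications

We first compute the least electrostatic energy that a texture can store under three applied fields.

**Corollary 1.** *Let $\beta\ge64$, and let $F\ne0$ have singular values $f_1\ge f_2\ge f_3\ge0$. Then*
$$\min_{D\in\mathcal G_X}\operatorname{tr}(FDF^T)=W(f)-\frac1\beta\big(\beta f_3-\tau(f_2/f_1)f_2\big)_+^2.$$
*This function is the quasiconvex envelope of $W$.*

*Proof.* Since $W(F)=\min_Q\operatorname{tr}(F\mathsf D(Q)F^T)$, formula (1) identifies the minimum with the quasiconvex envelope. By invariance and continuity we may take $F=\operatorname{diag}(f)$ with $f_2>0$. Put $f_*=\tau f_2/\beta$.

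If $f_3\ge f_*$, choose $\theta$ such that $d_3=\tau f_2/f_3$, and use (6) and Theorem 2.

If $f_3<f_*$, apply Theorem 2 at $(f_1,f_2,f_*)$, where $\Psi=W$. As $D_{33}\le\beta$, we get $\operatorname{tr}(FDF^T)\ge W(f)$. Equality holds for the constant director $e_3$. ∎

**Corollary 2.** *Let $\beta\ge64$ and $\tau\in[s,K]$. The least $\lambda$ such that $\operatorname{diag}(\lambda,\tau,\tau)\in\mathcal G_X$ is $1+(s-1)\chi(\tau)$. If $K$ is irrational, $\mathcal G_X$ cannot be described by finitely many polynomial inequalities.*

*Proof.* The first claim follows from Proposition 1 and from (7) with $\theta=1$, which does not use the ordering of the $\lambda_i$. For $\tau=K$ use $D\ge I$ instead of (7). If $\mathcal G_X$ were semialgebraic, so would be $\chi$. It would then vanish at $\tau=K$ to a rational order, whereas that order is $K$. ∎

**Remark 1.** The bound of [5] reads $4\det D\ge s^2\operatorname{tr}D+s^3$. It holds for $\operatorname{diag}(1,\tau,\tau)$ whenever $\tau\ge3$. So on the whole interval $3\le\tau<K$ it does not detect the constraint in Corollary 2.

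**Remark 2.** The hypothesis $\beta\ge64$ enters only through Lemma 1*c)*, and we have not optimised it. We expect (5) to describe the G-closure for all $\beta>1$, but for $1<\beta<64$ we have proved only the inner bound. We do not treat negative anisotropy, nor the finer question of which G-limits are compatible with a prescribed weak limit of $Q_k$.

## 6 Appendix

*Proof of Lemma 3.* Let $\mathcal K_1$ be the set of centres of closed balls of radius $2\varepsilon$ contained in $\mathcal K$. Let $\mathcal K_2$ be its closed $\varepsilon$-neighbourhood. Both sets are convex, and they contain $\overline F$ for small $\varepsilon$.

**Penalisation.** Let $v_n$ minimise $\langle|v-u|^2+n\operatorname{dist}^2(\nabla v,\mathcal K_2)\rangle$ over $\overline Fx+H^1_{\rm per}$. Comparison with $\overline Fx$ bounds this energy. Along a subsequence, $v_n\to v$ weakly in $H^1$ and strongly in $L^2$, with $\nabla v\in\mathcal K_2$. This gives *a)*.

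Write
$$\nabla v_n=P_n+\varepsilon N_n+M_n/n,$$
where $P_n$ and $P_n+\varepsilon N_n$ are the projections of $\nabla v_n$ onto $\mathcal K_1$ and $\mathcal K_2$. With $m_n=|M_n|$, we have $M_n=m_nN_n$ and $|N_n|\le1$, with equality where $m_n>0$. The Euler–Lagrange equation is
$$v_n-u=\operatorname{div}M_n.$$

**Difference quotients.** Let $\Delta$ denote the increment under translation by $he_i$. Since $M_n$ is an outer normal to $\mathcal K_1$ at $P_n$, we have $\Delta M_n:\Delta P_n\ge0$. The properties of $N_n$ give $\Delta M_n:\Delta N_n\ge\frac12m_n|\Delta N_n|^2$. Hence
$$\begin{aligned}\Big\langle\frac1n|\Delta M_n|^2+\frac\varepsilon2m_n|\Delta N_n|^2\Big\rangle&\le\langle\Delta M_n:\Delta\nabla v_n\rangle\\&=\langle\Delta(u-v_n)\cdot\Delta v_n\rangle\le\tfrac14\langle|\Delta u|^2\rangle.\end{aligned}$$
Divide by $h^2$, let $h\to0$ and sum over $i$. We obtain $M_n\in H^1$ and
$$\langle(\nabla u-\nabla v_n):\nabla v_n\rangle\ge0,\qquad\langle\mathbf 1_{m_n>0}\,m_n|\nabla N_n|^2\rangle\le C.$$
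Here $\nabla N_n$ is computed from $N_n=M_n/|M_n|$ by the chain rule, and $C$ is independent of $n$. The first inequality gives *c)* by weak lower semicontinuity.

**The coincidence set.** For $\varrho>0$, the field $T=\min(m_n,\varrho)N_n$ is the projection of $M_n$ onto a ball, so it belongs to $H^1$. On $\{m_n\le\varrho\}$ we have $\operatorname{div}T=v_n-u$ a.e. On the complement $\nabla T=\varrho\nabla N_n$, whose $L^2$ norm there is at most $C\sqrt\varrho$. Moreover
$$|\langle\operatorname{div}T\cdot(v_n-u)\rangle|=|\langle T:\nabla(v_n-u)\rangle|\le C\varrho.$$
Therefore
$$\langle\mathbf 1_{m_n\le\varrho}|v_n-u|^2\rangle\le C(\varrho+\sqrt\varrho). \tag{15}$$

Since $M_n$ is also an outer normal to $\mathcal K_2$,
$$\langle m_n\operatorname{dist}(\nabla v,\partial\mathcal K_2)\rangle\le\langle M_n:(\nabla v_n-\nabla v)\rangle=\langle(u-v_n)\cdot(v_n-v)\rangle\to0.$$
Thus $m_n\to0$ in measure on $E=\{\nabla v\notin\partial\mathcal K_2\}$. Letting $n\to\infty$ and then $\varrho\to0$ in (15) gives $v=u$ a.e. on $E$. Hence $\nabla v=\nabla u$ a.e. on $E$. Every point of $\partial\mathcal K_2$ lies within $2\varepsilon$ of $\partial\mathcal K$, so *b)* follows. ∎

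*Proof of Lemma 4.* In this proof $a,b,c$ denote the entries of a diagonal matrix, in any order.

**Convexity.** We have $\operatorname{diag}(a,b,c)\in\mathcal C$ exactly when
$$a^2+b^2+c^2\le4\quad\text{and}\quad\begin{pmatrix}2&-c&-b\\-c&2&-a\\-b&-a&2\end{pmatrix}\ge0.$$
These conditions are convex. By [7], an $SO(3)\times SO(3)$-invariant function is convex if and only if its restriction to diagonal matrices is convex. Applying this to the gauge of $\mathcal C$ shows that $\mathcal C$ is convex.

For the estimates we may take $G=\operatorname{diag}(a,b,c)$. Then $2S=\operatorname{diag}(a+bc,\,b+ac,\,c+ab)$. On $\partial\mathcal C$ we have $g_1\ge1\ge g_3$, and expanding the definition gives
$$\rho=\begin{cases}(g_1-1)(1-g_2g_3),&g_2\le1,\\(g_1+g_2-2)(1-g_3)-(g_1-1)(g_2-1),&g_2\ge1.\end{cases} \tag{16}$$

**Nonnegative determinant.** We may assume $a,b,c\in[0,2]$, with $a^2+b^2+c^2+abc=4$. Then $k=2$ and
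$$1-\frac{a+bc}2=\frac{(b-c)^2}{2(2+a)}\ge\frac{(b-c)^2}8.$$
The same holds for the other two entries of $S$. Hence $\mu_1\le1$ and
$$k-\mu_1-\mu_2\ge\tfrac18\big[(g_1-g_2)^2+(g_2-g_3)^2\big]\ge\tfrac1{16}(g_1-g_3)^2.$$
By (16), $\rho\le2(g_1-1)(1-g_3)\le\frac12(g_1-g_3)^2\le2$. All claims follow.

**Negative determinant.** Now $a^2+b^2+c^2=4$ and $|abc|\le8/(3\sqrt3)<1.6$. Thus $k=2-\frac12|abc|\ge1$.

The numbers $x=|a|$ and $y=|bc|\le2-x^2/2$ lie in $[0,2]$ and satisfy $x+y\le\frac52$. Hence $|a+bc|=|x-y|\le2$, and
$$xy+|x-y|\le\tfrac14(x+y)^2+1<3.$$
This proves $\mu_1\le1$ and $k-\mu_1\ge\frac12$.

If $g_2\le1$, then (16) gives
$$\rho\le(g_1-1)(3-g_1^2/2)\le(g_1-1)(5-2g_1)\le\tfrac98.$$
If $g_2\ge1$, then $\rho=1-\frac12(\sigma_1(g)-2)^2\le1$. So it suffices to prove $k-\mu_1-\mu_2\ge\frac15$.

We have $|a+bc|+|b+ac|=\max_\pm|a\pm b|\,|1\pm c|$, and we may change the signs of $b$ and $c$ simultaneously. It is therefore enough to show that
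$$J:=|a+b|\,|1+c|+|abc|\le\tfrac{18}5\qquad\text{whenever }a^2+b^2+c^2=4,\ abc\le0.$$
Put $r=\sqrt{4-c^2}$ and $m=|a+b|$. Note that $r\le2$ and $r|c|\le2$.

Suppose $c\ge0$ and $ab\le0$. Then $m\le r$ and $J=m(1+c)+\frac c2(r^2-m^2)$. This is nondecreasing in $m\in[0,r]$, because $cr\le1+c$. Thus
$$J\le r(1+c)\le\tfrac34r^2+\tfrac13(1+c)^2=\tfrac{18}5-\tfrac5{12}\big(c-\tfrac45\big)^2.$$

Suppose $c\le0$ and $ab\ge0$. Then $m\le\sqrt2\,r$. For $|c|\le1$ we get $J\le2\sqrt2(1-|c|)+2|c|<3$. For $|c|\ge1$ we have $|1+c|\le|c|/2$, so $J\le\sqrt2+1.6<\frac{18}5$. ∎
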